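# The Zariski topology determines varieties over arbitrary fields and arithmetic schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every homeomorphism between integral varieties over arbitrary fields comes from an isomorphism of their perfected normalizations, apart from the two cases where this is known to fail: dimension at most one, and surfaces over algebraic extensions of finite fields. We prove the same for integral schemes of finite type over $\mathbb Z$ of dimension at least three. In particular, Kollár's reconstruction conjecture holds for all normal varieties.

## 1. Introduction

Does the topological space $|X|$ determine the scheme $X$? The best previous results are the following.

* Kollár, Lieblich, Olsson and Sawin [KLOS, Ko] proved that it does for normal **projective** geometrically irreducible varieties in **characteristic zero**, under one of three hypotheses: $\dim X\ge4$; or $\dim X\ge3$ and the fields are finitely generated; or $\dim X\ge2$ and the fields are uncountable. Projective spaces are also treated in [Ko].
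* Castle and O'Gorman [CO] treated quasi-projective varieties of dimension $\ge2$ over **uncountable algebraically closed** fields of any characteristic, up to normalization and purely inseparable maps.

Call a field *locally finite* if it is algebraic over a finite field. Reconstruction fails for curves. It also fails for surfaces over locally finite fields: Wiegand [W1, W2] showed that all irreducible affine surfaces over such fields are homeomorphic to one another and to $\operatorname{Spec}\mathbb Z[x]$. Kollár [Ko, §1] conjectured that reconstruction holds for all seminormal geometrically irreducible varieties of dimension $\geq 2$ in characteristic zero.

We show that, up to normalization and perfection, the known failures are the only ones. For an integral scheme $X$ with function field $F$, let $X^\natural$ be the normalization of $X$ in the perfect closure $F^{\rm perf}$. In characteristic zero this is the usual normalization.

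**Theorem A.** *Let $X,X'$ be integral schemes of finite type over arbitrary fields $k,k'$. Assume that $\dim X\ge3$, or that $\dim X=2$ and $k$ is not locally finite. Then every homeomorphism $\varphi:|X|\to|X'|$ lifts to an isomorphism of schemes $X^\natural\to X'^\natural$. The lift is unique in characteristic zero, and unique up to an integer power of Frobenius in positive characteristic.*

**Theorem B.** *The same conclusion holds for integral schemes $X,X'$ of finite type over $\mathbb Z$ with $\dim X\ge3$.*

The examples above show that the hypotheses are sharp. Reducible schemes can be treated one component at a time. The new cases include arbitrary surfaces over $\mathbb Q$ and $\overline{\mathbb Q}$, threefolds over $\overline{\mathbb Q}$, non-proper varieties over countable fields, varieties over finite fields, and arithmetic schemes.

**Corollary C.**

1. *Let $X,X'$ be normal geometrically integral varieties of dimension $\ge2$ over $k,k'$, with $\operatorname{char}k=0$. Every homeomorphism $|X|\to|X'|$ is the composite of a field isomorphism $k\cong k'$ and an isomorphism of $k'$-varieties. If $k$ is algebraically closed, "normal" may be replaced by "seminormal".*
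2. *For normal $X,X'$ of positive characteristic as in Theorem A, homeomorphisms are the same as isomorphisms of perfections modulo Frobenius.*
3. *Two finitely generated normal domains of characteristic zero and Krull dimension $\ge3$ are isomorphic if their posets of prime ideals are isomorphic.*

*Proof.* Parts 2 and 3 are immediate. For 1, the ground field is the largest subfield of $\mathcal O(X)$, because a nonconstant function takes a root of unity as a value. So an isomorphism of schemes preserves it. Over an algebraically closed field of characteristic zero, the functions on a seminormal variety are the functions on its normalization that are constant on fibres. ∎

Part 1 is Kollár's conjecture, with a necessary restriction. For the seminormal ring $\{f\in\mathbb R[x,y]:f(i,0)\in\mathbb R\}$, normalization is a homeomorphism but not an isomorphism. A relation with perfections as in part 2 was conjectured for proper varieties in [KLOS2].

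**Method.** Following Kollár, we study which subsets of a reducible subvariety are cut out by divisors. The main new step (§§3–4) shows, using Néron specialization, that a homeomorphism preserves local intersection multiplicities up to weights. This step is local, so it needs no properness. In §5 we use it to transport multiplicative groups of functions, together with their values. In §6 we recover addition, by an argument related to those of Bogomolov–Tschinkel [BT] and Cadoret–Pirutka [CP]. The earlier reconstruction theorems are not used.

## 2. Conventions and standard results

We use Bertini's theorems [Jo] and the following classical results from [La]: the Mordell–Weil and Lang–Néron theorems, finite generation of unit groups, and Hilbert irreducibility for infinite finitely generated fields. We also use four specific statements.

* **Benoist** [Be]. For a geometrically integral surface in $\mathbb P^N$ and $e\ge2$, the hypersurfaces of degree $e$ that do not cut out a geometrically irreducible, generically reduced curve form a closed set of codimension $\ge e-1$.
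* **Kaplansky** [Ka]. If $K$ is perfect and not locally finite, $L/K$ is finite, and $L^\times/K^\times$ is torsion, then $L=K$.
* **Kollár** [Ko, §§1, 3]. For an irreducible quasi-projective variety of dimension $\ge2$ over a perfect field, the field is locally finite if and only if every finite closed subset of every irreducible curve is the set-theoretic intersection of that curve with a divisor.
* **Ihara–Serre–Tate** [La, Ch. 8]. In characteristic zero, an irreducible curve in $\mathbb G_m^2$ with infinitely many torsion points is a torsion translate of a subtorus.

Write $F,F'$ for the function fields, $d$ for the dimension, and $A'=\varphi(A)$ for a point or subset $A$ of $X$. Elements of $F^\times_{\mathbb Q}=F^\times\otimes\mathbb Q$ are called *$\mathbb Q$-functions*. On a normal scheme, a $\mathbb Q$-function has a divisor, and it has a value in $\kappa(q)^\times_{\mathbb Q}$ at each point $q$ off that divisor. Roots of unity become $1$ in these groups.

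A function is *constant* if it is algebraic over the ground field. On a normal variety, a prime divisor $C$ is *$h$-vertical* if $h|_C$ is constant or $\infty$. We use two elementary facts.

**(F1)** A nonconstant function takes root-of-unity values on a dense set of closed points. Over a field that is not locally finite, a $\mathbb Q$-function with value $1$ at all closed points of a dense open set equals $1$.

**(F2)** Algebraically dependent nonconstant functions have the same vertical divisors. Algebraically independent functions have only finitely many in common.

**Shrinking.** Replacing $X$ by $(X\otimes k^{\rm perf})_{\rm red}$ changes neither $|X|$ nor $X^\natural$. So we assume that $k,k'$ are perfect. The complement of a divisor in a regular affine scheme is affine, and $\varphi$ preserves codimension. We can therefore pass to corresponding dense open sets that are both smooth and affine, and we can remove further divisors at will. We work on such open sets until §7, and replace $k,k'$ by their algebraic closures in $F,F'$. If $d=2$, Kollár's criterion shows that $k'$ is not locally finite.

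**Flags.** A *flag* on a regular scheme is a pair $(Z,q)$, where $Z$ is a prime divisor and $q\in Z$ is a point of codimension two in the scheme. Let $E$ be a divisor whose support does not contain $Z$, with local equation $e$ at $q$. Put
$$i_q(E,Z)=\operatorname{ord}_{\mathcal O_{Z,q}}(e|_Z),$$
where the order is defined by lengths, and extend linearly to $\mathbb Q$-divisors. For a prime divisor $D\ne Z$, this number is positive if $q\in D$ and zero otherwise.

Call the flag *simple* if, for every $h\in\kappa(Z)^\times$, some positive power of $h$ or of $h^{-1}$ lies in $\mathcal O_{Z,q}$. This holds if $Z$ is regular at $q$. At a simple flag, a function of order $\ge0$ has a power that is regular, and that power vanishes at $q$ exactly when the order is positive.

A *generic surface* of $X$ is the generic fibre of a smooth morphism $X\to\mathbb A_k^{d-2}$. It is a smooth affine surface over a field that is not locally finite.

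**Lemma 2.1.** *Let $P$ be a finite set of codimension-two points of $X$, and let $J$ be the radical of the semilocal ring $\mathcal O_{X,P}$.*

1. *After removing a divisor that avoids $P$, some generic surface contains $P$.*
2. *For any $n$, each element of $\mathcal O_{X,P}$ is congruent modulo $J^n$ to a nonzero element with at most one prime factor, ignoring multiplicity.*

*Proof.* By the Chinese remainder theorem, choose $d-2$ elements of $\mathcal O_{X,P}$ that restrict to a separating transcendence basis of $\kappa(q)/k$ for every $q\in P$. They define a map that is smooth at $P$, which gives 1.

For 2, multiply the element by a unit so that it is regular on this surface $\mathcal X$. Take a finite-dimensional space of regular functions that vanish to order $n$ at $P$ and define an immersion of $\mathcal X\setminus P$ into projective space. After adding a general member of this space, the zero set is irreducible by Bertini. ∎

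## 3. Rigidifying a curve on a surface

We need the following form of Néron's specialization theorem. The proof follows [Se, §11.1].

**Lemma 3.1.** *Let $K$ be a field that is not locally finite. Let $J$ be an abelian variety over $\bar K(t)$, let $M/\bar K(t)$ be finite, and let $\Lambda\subset M^\times$ be finitely generated. For infinitely many $c\in K$, the specialization maps*
$$J(\bar K(t))_{\mathbb Q}\to J_c(\bar K)_{\mathbb Q},\qquad \Lambda_{\mathbb Q}\to\bar K^\times_{\mathbb Q}$$
*are injective, the second at every place of $M$ over $t=c$. If $K$ is a number field, we may take $c\in\mathbb Z$.*

*Proof.* Up to isogeny, $J$ is the product of a constant abelian variety and an abelian variety $J_1$ with trivial trace. Specialization is bijective on the constant factor, and $J_1(\bar K(t))$ is finitely generated by Lang–Néron. So it suffices to treat a finitely generated subgroup $\Gamma\subset G(M)$, where $G=J_1\times\mathbb G_m$.

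Both $G$ and $\Gamma$ are defined over a finite extension $M_0$ of $K_0(t)$, for some infinite finitely generated field $K_0\subset K$. If $K$ is a number field, take $K_0=\mathbb Q$. Replace $\Gamma$ by its division hull in $G(M_0)$, which is still finitely generated. Fix a prime $\ell\ne\operatorname{char}K$, and let $M_1=M_0(\ell^{-1}\Gamma)$. This is a finite Galois extension of $M_0$.

Apply Hilbert irreducibility to the separable part of $M_1/K_0(t)$. It gives infinitely many $c\in K_0$, integers if $K_0=\mathbb Q$, with only one place of $M_1$ over $c$. Discarding finitely many, we may assume that $G$ has good reduction and $\Gamma$ is integral there.

Let $\gamma\in\Gamma$ specialize to zero. Exactly one solution of $\ell\delta=\gamma$ specializes to zero. The Galois group fixes the place, so it fixes $\delta$, and hence $\delta\in\Gamma$. The kernel of specialization is thus finitely generated and $\ell$-divisible, so it is finite. ∎

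**Proposition 3.2.** *Let $\mathcal X$ be a smooth integral affine surface over a field $K$ that is not locally finite. Let $0\ne f\in\mathcal O(\mathcal X)$ and $U=\mathcal X\setminus V(f)$. Let $Z\subset U$ be a nonempty reduced closed curve, and let $S\subset\mathcal X$ be a finite set of closed points. There are distinct irreducible curves $T,W\subset\mathcal X$, avoiding $S$ and not contained in $Z\cup V(f)$, with the following properties.*

*(i) $T\cap W=W\cap V(f)$, the curve $W$ meets every component of $Z$, and every flag $(W,q)$ is simple.*

*Let $E$ be any $\mathbb Q$-divisor on $U$ whose support avoids $Z\cap W$, and such that $i_q(E,W)=0$ for all closed points $q\in W\cap U$.*

*(ii) If $i_q(E,C)=0$ for all simple flags $(C,q)$ with $C$ a component of $Z$, then $E=\operatorname{div}g$ on $U$, for a $\mathbb Q$-function $g$ with $g|_Z=1$.*

*(iii) If $Z$ is connected and $Z\cap\operatorname{Supp}E\subset T$, then $E=\operatorname{div}g+nT$ on $U$, with $g|_Z=1$ and $n\in\mathbb Q$.*

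*Proof.* Extension to $K^{\rm perf}$ is a homeomorphism. It is bijective on $\mathbb Q$-divisors and $\mathbb Q$-functions, and multiplies each $i_q$ by a positive constant. A flag whose reduced preimage is regular is simple. So we may assume that $K$ is perfect and, after enlarging $K$ inside $\mathcal O(\mathcal X)$, that $\mathcal X$ is geometrically integral. Let $\Sigma=\operatorname{Sing}Z$.

*The pencil.* Choose a normal projective compactification $\bar{\mathcal X}$ whose boundary is the support of a very ample effective divisor $A$. For $e\gg0$, the space $L=H^0(\bar{\mathcal X},eA)\subset\mathcal O(\mathcal X)$ consists of forms of degree $e$. It contains $1$ and $f$, and the section $f$ vanishes exactly on $\partial=\bar{\mathcal X}\setminus U$.

For $u\in L$, put $t=u/f$ and $\bar W_c=\{u=cf\}$. A general $u$ has these properties:

* Every $\bar W_c$ with $c\in\bar K$ is irreducible. Indeed, a general line through $[f]$ meets Benoist's exceptional set only at $[f]$.
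* The curve $\bar W_0$ is smooth and lies in the smooth locus of $\bar{\mathcal X}$. It is transversal to $\partial_{\rm red}$ and avoids $S\cup\Sigma\cup(\bar Z\cap\partial)$.
* For each geometric component $C$ of $Z$, the map $t:C\to\mathbb A^1$ is finite, and none of its fibres is contained in $\Sigma$. Indeed, $t$ separates the geometric points of $\Sigma$, and its fibre through $z\in\Sigma\cap C$ has multiplicity $\operatorname{mult}_zC<e\deg C$ at $z$.

Put $T=\bar W_0\cap\mathcal X$. Now work over $\bar K$, and let
$$\mathcal W=\{(x,c):u(x)=cf(x)\}\subset\bar{\mathcal X}\times\mathbb A^1.$$
This is a smooth surface, proper over $\mathbb A^1$. It is the union of $U$ and the disjoint sections $\{b\}\times\mathbb A^1$ for $b\in\bar W_0\cap\partial$. Let $J$ be the Jacobian of its generic fibre.

*The choice of $W$.* For each $C$, choose a finitely generated group $\Lambda_C$ of units on $C\setminus(\Sigma\cup T)$ that generates all such units modulo constants. Let $M/\bar K(t)$ be a finite normal extension into which every $\bar K(C)$ embeds. Let $\Lambda$ be generated by $t$, the constants $t(z)$ for $z\in\Sigma$, and the images of the $\Lambda_C$ under all $\bar K(t)$-embeddings into $M$.

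Choose $c\ne0$ by Lemma 3.1, with $\bar W_c$ smooth and avoiding $S\cup\Sigma$. Put $W=\bar W_c\cap\mathcal X$. Then (i) holds.

*The divisor $E$ is principal.* Add a combination of the sections to the closure of $E$ in $\mathcal W$, so that the restriction to $\bar W_c$ is the zero divisor. The resulting divisor has degree zero on the generic fibre, and its class specializes to zero. Its class in $J(\bar K(t))_{\mathbb Q}$ is therefore zero. All fibres are irreducible, so it equals $\operatorname{div}g$ on $\mathcal W$ for some $\mathbb Q$-function $g$.

The restriction $g|_{\bar W_c}$ is constant, and we normalize it to be $1$. This makes $g$ unique. Hence $g$ is Galois invariant and descends to $K$.

*The restriction of $g$ to $Z$.* In both (ii) and (iii), $g|_C$ is a constant times some $\lambda\in(\Lambda_C)_{\mathbb Q}$. It has value $1$ at every point of $C$ over $t=c$. For two embeddings $\iota_1,\iota_2:\bar K(C)\to M$, the quotient $\iota_1\lambda/\iota_2\lambda$ therefore specializes to $1$, and so equals $1$. Taking the norm gives
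$$g|_C=r_C(t),\qquad r_C\in\bar K(t)^\times_{\mathbb Q},\qquad r_C(c)=1.$$

In case (ii), every fibre of $t|_C$ contains a smooth point of $Z$, where $g|_C$ has order zero. So $r_C$ has no finite zero or pole, and $r_C=1$.

In case (iii), $r_C$ has no zero or pole outside $\{0,\infty\}$, so $r_C=(t/c)^{n_C}$. Conjugate components have equal exponents. If two components $C_1,C_2$ meet at $z$, then $g$ is a unit at $z$, so
$$(t(z)/c)^{n_{C_1}}=(t(z)/c)^{n_{C_2}}.$$
By the choice of $c$, the number $t(z)/c$ is not a root of unity. Since $Z$ is connected, all $n_C$ equal one number $n$. Replacing $g$ by $g(t/c)^{-n}$ proves (iii). ∎

**Remark 3.3.** The construction allows two refinements, needed only in §8.

(a) We can require $W$ to meet, and be different from, a given irreducible curve in $U$. Indeed, a general $t$ is nonconstant on that curve.

(b) Suppose $K$ is a number field, $\mathcal O(\mathcal X)=R\otimes\mathbb Q$ for a subring $R\ni f$, and $N\ge1$. Then we can take $u\in1+NR$ and $c\in N\mathbb Z$. The set $1+N(L\cap R)$ is Zariski dense in $L$, and Lemma 3.1 can be applied to the variable $t/N$.

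## 4. Intersection multiplicities are preserved

In this section $X$ is as in §2, while $X'$ may be any regular integral affine scheme of finite type over a field or over $\mathbb Z$.

Call a flag $\alpha=(Z,q)$ on $X$ *good* if $(Z',q')$ is simple. Put
$$i_\alpha(D)=i_q(D,Z),\qquad i'_\alpha(D)=i_{q'}(D',Z').$$
A prime divisor $D$ is *incident* to $\alpha$ if $q\in D$ and $D\ne Z$. Two flags are *apart* if the point of each lies outside the divisor of the other. Given flags $\alpha_1,\dots,\alpha_n$, put $\rho(D)=(i_{\alpha_j}(D))_j$ and $\rho'(D)=(i'_{\alpha_j}(D))_j$.

**Lemma 4.1.** *Let $\alpha_j=(Z_j,q_j)$, $1\le j\le n$, be good flags that are pairwise apart. Let $D_1,\dots,D_n$ be prime divisors different from the $Z_j$. If the vectors $\rho'(D_l)$ span $\mathbb Q^n$, then so do the vectors $\rho(D_l)$.*

*Proof.* Put $S=\{q_1,\dots,q_n\}$ and $\Delta=\bigcup D_l$. Removing divisors that avoid $S$, we may assume that all $D_l$ and $D_l'$ are principal. Fix $j$. We show that the $j$-th basis vector lies in the span of the $\rho(D_l)$.

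Choose codimension-two points $r_m\in Z_m\setminus(\Delta\cup S)$. By Lemma 2.1, there is a generic surface $\mathcal X$ containing $S$ and the $r_m$, and there is a prime divisor $Z_0$ containing all $r_m$ and avoiding $S$. Put $Z=Z_0\cup\dots\cup Z_n$. Near $q_m$ it coincides with $Z_m$.

By hypothesis, some $h\in F'^\times$ with divisor supported on $\Delta'$ has positive order at $(Z_j',q_j')$ and order zero at the other flags. These flags are simple. After replacing $h$ by a power, $h|_{Z'}$ is therefore regular at $S'$, and $q_j'$ is the only point of $S'$ where it vanishes.

Let $B'\subset Z'\cap\Delta'$ be the closed set where $h|_{Z'}$ is not regular, and let $B=\varphi^{-1}(B')$. Choose $f_0\in\mathcal O(X)$ that vanishes on $B$ but at no $q_m$ or $r_m$. Let $f$ be the product of $f_0$ and an equation of $\Delta$. Put $U=\mathcal X\setminus V(f)$. The curve $Z\cap U$ is connected.

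Apply Proposition 3.2 to $f$, $Z\cap U$ and $S$, and write $T,W$ also for the closures in $X$. After removing the preimage of a hypersurface of $\mathbb A^{d-2}$, we have $W\cap V(f)\subset T$ on all of $X$.

Put $Y=Z\cup W$. Outside $T'\cup V(f_0)'$, every point of $Y'\cap\Delta'$ lies off $W'$ and off $B'$. So $h|_{Y'}$ is regular outside $T'\cup V(f_0)'$. Extend it to a regular function on the affine scheme $X'\setminus(T'\cup V(f_0)')$. Let $H'$ be the closure of its zero set, and give $H=\varphi^{-1}(H')$ its reduced structure. Then $H$ is a divisor, and
$$H\cap Y\subset T\cup V(f),\qquad H\cap S=\{q_j\}.\tag{4.1}$$

On $U$, the divisor $H$ misses $W$ and meets $Z$ only in $T$. Proposition 3.2(iii) gives a $\mathbb Q$-function $g$ with $g|_Z=1$ such that $H-\operatorname{div}g$ is supported, on $\mathcal X$, in $\Delta\cup V(f_0)\cup T$.

Now $\rho(\operatorname{div}g)=0$, and $V(f_0)\cup T$ avoids $S$. So $\rho(H)$ lies in the span of the $\rho(D_l)$. By (4.1), it is a positive multiple of the $j$-th basis vector. ∎

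**Proposition 4.2.** *There are positive rational numbers $w(D)$, indexed by prime divisors, and $\lambda_\alpha$, indexed by good flags, with the following property. The linear map $\theta$ on $\mathbb Q$-divisors given by $\theta(D)=w(D)D'$ satisfies*
$$i_{q'}(\theta E,Z')=\lambda_\alpha\, i_q(E,Z)$$
*for every good flag $\alpha=(Z,q)$ and every $E$ whose support does not contain $Z$.*

*Proof.* *Step 1: there are enough flags.* Let $D$ be a prime divisor, and take finitely many flags whose divisors differ from $D$. We construct a good flag that is incident to $D$ and apart from all of them.

Choose a codimension-two point $q\in D$ outside their divisors. Choose a function on $X'$ that lies in $\mathfrak m_{q'}\setminus\mathfrak m_{q'}^2$ and is a unit at the images of their points and at one further codimension-two point of $D'$. The component $Z'$ of its zero divisor through $q'$ gives the required flag.

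*Step 2: there are enough divisors.* Fix flags that are pairwise apart. Call $\rho(D)$, taken up to a positive scalar, the *type* of $D$. Every nonzero vector in $\mathbb Q_{\ge0}^n$ is the type of a prime divisor.

To see this, choose $e_j$ in the semilocal ring of the points $q_m$, vanishing at $q_j$ but not along $Z_j$, and invertible at the other points. A product of powers of the $e_j$ has the required type. Its orders do not change under a perturbation by a high power of the radical, so Lemma 2.1(2) applies.

*Step 3: ratios are linear.* Take three good flags $\alpha,\beta,\gamma$ that are pairwise apart. If $D$ is incident to two of them, Lemma 4.1 with $n=2$ shows that the ratio of the corresponding entries of $\rho'(D)$ depends only on the ratio for $\rho(D)$.

Rescale the coordinates of $\rho'$ so that type $(1:1:1)$ goes to $(1:1:1)$. Then $(1:1:s)$ goes to $(1:1:\chi(s))$, for a function $\chi$ on $\mathbb Q_{>0}$ with $\chi(1)=1$. The linearly dependent types
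$$(1:0:s),\quad(0:1:t),\quad(1:1:s+t)$$
go to
$$(1:0:\chi(s)),\quad(0:1:\chi(t)),\quad(1:1:\chi(s+t)).$$
Lemma 4.1 with $n=3$ gives $\chi(s+t)=\chi(s)+\chi(t)$. Hence $\chi$ is the identity.

Put $r_\alpha(D)=i'_\alpha(D)/i_\alpha(D)$. We have shown that, for good flags $\alpha,\beta$ that are apart, the number
$$c(\alpha,\beta)=r_\alpha(D)/r_\beta(D)$$
is the same for all $D$ incident to both.

*Step 4: the weights.* By Step 2, $c(\alpha,\beta)c(\beta,\gamma)=c(\alpha,\gamma)$ whenever the three flags are pairwise apart. Fix a good flag $\alpha_0$, and set
$$\lambda_\alpha=c(\alpha,\gamma)\,c(\gamma,\alpha_0)$$
for a good flag $\gamma$ apart from $\alpha$ and $\alpha_0$. Two choices of $\gamma$ give the same value, by comparison with a third flag apart from all four. It follows that $c(\alpha,\beta)=\lambda_\alpha/\lambda_\beta$.

Thus $\lambda_\alpha/r_\alpha(D)$ takes the same value on any two good flags that are incident to $D$ and apart. By Step 1, it takes the same value on all good flags incident to $D$. Define $w(D)$ to be this value. ∎

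## 5. Transporting functions and their values

Keep the setting of §4. After shrinking, fix a generic surface $\mathcal X'$ of $X'$. In §8, $X'$ will instead be smooth of relative dimension two over $\mathbb Z$, and then we take $\mathcal X'=X'_{\mathbb Q}$.

Call a point of $X$ *visible* if its image lies in $\mathcal X'$, and call a prime divisor visible if its generic point is. Every prime divisor through a visible point is visible. In this section, $q$ denotes a visible point of codimension two, and $P,Q$ denote nonempty finite sets of such points.

**Proposition 5.1.** *There are homomorphisms $\Theta:F^\times_{\mathbb Q}\to F'^\times_{\mathbb Q}$ and $\theta_q:\kappa(q)^\times\to\kappa(q')^\times_{\mathbb Q}$ such that, for $f\in F^\times$:*

1. *$\operatorname{div}\Theta(f)=\theta(\operatorname{div}f)$ on $\mathcal X'$;*
2. *$\Theta(f)(q')=\theta_q(f(q))$ if $f$ is a unit at $q$;*
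3. *$\Theta(f)|_{C'}=1$ if $f$ is a root of unity along a visible prime divisor $C$.*

*Proof.* Let $U_P$ be the group of functions that are regular with value $1$ at every point of $P$.

*Step 1: for $f\in U_P$, there is a $\mathbb Q$-function $g$ with $\operatorname{div}g=\theta(\operatorname{div}f)$ on $\mathcal X'$ and $g=1$ on $P'$.*

Assume $f\ne1$. Let $Z$ be the union of the prime divisors that meet $P$ and along which $f=1$. It contains $P$. Apply Proposition 3.2 twice to $Z'\cap\mathcal X'$, with $U=\mathcal X'$. We obtain curves $W_1',W_2'\subset\mathcal X'$ that avoid $Z'\cap\operatorname{Supp}\theta(\operatorname{div}f)$, with $W_2'$ also avoiding $Z'\cap W_1'$. Let $W_1,W_2$ be the corresponding prime divisors of $X$.

Let $Q$ consist of $P$ and the visible points of $Z\cap(W_1\cup W_2)$. Then $f\in U_Q$. The divisors $W_1,W_2$ define comaximal prime ideals of $\mathcal O_{X,Q}$. Choose $e$ in this ring with $e|_{W_1}=0$ and $e|_{W_2}=1$, and put
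$$f_1=1+e(f-1),\qquad f_2=f/f_1.$$
Each $f_i$ lies in $U_Q$ and equals $1$ along $Z\cup W_i$. By Proposition 4.2, the divisor $\theta(\operatorname{div}f_i)$ satisfies the hypotheses of Proposition 3.2(ii) for $W_i'$. So it equals $\operatorname{div}g_i$, with $g_i|_{Z'}=1$. Take $g=g_1g_2$.

*Step 2: removing the ambiguity.* Call $P$ *large* if evaluation on $P'$ is injective on $\mathcal O(\mathcal X')^\times_{\mathbb Q}$. Every dense open set contains a large set. Indeed, evaluation at one point has a finite-dimensional kernel, and by (F1) further points reduce that kernel to zero.

For large $P$, the function $g$ of Step 1 is unique. It defines a homomorphism $\Theta_P$ on $U_P$, which agrees with $\Theta_{P\cup Q}$ on $U_{P\cup Q}$.

*Step 3: values.* Let $P$ be large and $q\notin P$. Every element of $\kappa(q)^\times$ is $f(q)$ for some $f\in U_P$. The value $\Theta_P(f)(q')$ depends only on $f(q)$, because it is $1$ when $f\in U_{P\cup\{q\}}$. This defines $\theta_q$. Passing to unions shows that $\theta_q$ does not depend on $P$.

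*Step 4: gluing.* Suppose that $\prod f_i=1$, with $f_i\in U_{P_i}$ and each $P_i$ large. By Step 3, $\prod\Theta_{P_i}(f_i)$ has value $1$ at all closed points of a dense open subset of $\mathcal X'$. So it equals $1$ by (F1). The $\Theta_P$ therefore extend to a homomorphism on the group generated by the $U_P$ with $P$ large.

This group is $F^\times$. Given $f$, choose disjoint large sets $P,Q$ off its divisor, and write $f\in U_PU_Q$ by the Chinese remainder theorem. If $f$ is a unit at $q$, we can take $P,Q$ to avoid $q$ and both factors to be units at $q$. This proves 1 and 2. Part 3 follows from 2 and (F1), applied to the curve $C'\cap\mathcal X'$. ∎

We now return to varieties over fields.

**Lemma 5.2.** *Let $h\in F$ and $g\in F'$ be nonconstant. Suppose that infinitely many $h$-vertical prime divisors have $g$-vertical images. Then a prime divisor $C$ is $h$-vertical if and only if $C'$ is $g$-vertical.*

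*Proof.* Let $B$ be the normal projective curve whose function field is the algebraic closure of $k(h)$ in $F$. Define $B'$ from $g$ in the same way. Remove corresponding closed sets of codimension $\ge2$, so that $X\to B$ and $X'\to B'$ are morphisms.

Almost all fibres of these morphisms are irreducible. So there is an infinite family of prime divisors that are whole fibres on both sides. On either side, a prime divisor is non-vertical exactly when it meets infinitely many members of this family. ∎

## 6. Surfaces

Let $d=2$. Then $\mathcal X'=X'$, and every point is visible. Let $p$ be the characteristic exponent of $k'$. By (F1), Proposition 5.1 and Lemma 5.2, we have:

**(6.1)** *If $\operatorname{div}h\ne0$, then $\Theta(h)$ is nonconstant, and $C$ is $h$-vertical if and only if $C'$ is $\Theta(h)$-vertical.*

Call $x\in F$ *nice* if it satisfies three conditions: $k(x)$ is algebraically closed in $F$; the map $x:X\dashrightarrow\mathbb P^1$ has a point of indeterminacy; and exactly one prime divisor $C_b$ lies over each closed point $b\in\mathbb P^1$.

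For a rational map from a normal surface to a smooth projective curve, every closed fibre contains a curve whose closure passes through any given point of indeterminacy. Otherwise all functions on the affine complement of the corresponding point of the target would be regular there. In particular, every $C_b$ passes through each point of indeterminacy of $x$.

By Benoist's theorem, the ratio $u/v$ of two general cubic forms on a projective closure of $X$ is nice. Varying $u$ shows that nice functions generate $F$ over $k$.

Call a nice $y$ a *partner* of $x$ if the polar curve of $y$ is not $x$-vertical. Partners are algebraically independent. Any two nice functions have a common partner: choose its denominator to be nonzero at their points of indeterminacy.

**Lemma 6.2.** *For nice $x$, there are $x'\in F'$, a number $m_x\in\mathbb Q_{>0}$, and an injection $s_x:k\to k'$ fixing $0$ and $1$, such that for all $a\in k$,*
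$$x'|_{C_a'}=s_x(a),\qquad \Theta(x-a)\in k'^\times_{\mathbb Q}\cdot(x'-s_x(a))^{m_x}.$$

*Proof.* Let $\pi':X'\dashrightarrow B'$ be the pencil attached, as in Lemma 5.2, to a power of $\Theta(x)$. Its vertical curves are the $C_b'$. They have a common point, which must be a point of indeterminacy. Resolving $\pi'$ by blow-ups shows that $B'$ has genus zero. Also, every fibre of $\pi'$ contains some $C_b'$.

By (6.1) and (F2), $\Theta$ sends the nonconstant elements of $k(x)$ into $k'(B')^\times_{\mathbb Q}$. Hence it sends all of $k(x)^\times$ there. Two different curves $C_{b_1}',C_{b_2}'$ cannot lie in one fibre. Otherwise a function with a zero at $b_1$ and a pole at $b_2$ would be sent to a $\mathbb Q$-function on $B'$ with both a zero and a pole at the same point.

We obtain a bijection $b\mapsto b'$ on closed points, and numbers $w_b>0$ with
$$\operatorname{ord}_{b'}\Theta(r)=w_b\operatorname{ord}_b r\qquad(r\in k(x)^\times).$$
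The isomorphism $[b]\mapsto w_b[b']$ of $\mathbb Q$-divisor groups sends the degree-zero hyperplane into the degree-zero hyperplane, and therefore onto it. So $k'(B')^\times_{\mathbb Q}$ is generated by the constants and $\Theta(k(x)^\times_{\mathbb Q})$.

Let $b$ be a rational point, and let $h\in k'(B')$ be a unit at $b'$. Write $h=a\,\Theta(r)$, with $a\in k'^\times_{\mathbb Q}$ and $r(b)=1$. Proposition 5.1(3) gives $h(b')=a$. So $\kappa(b')^\times/k'^\times$ is torsion, and $b'$ is rational by Kaplansky's theorem.

Thus $B'\cong\mathbb P^1_{k'}$. Let $x'$ be the coordinate taking the values $0,1,\infty$ at $0',1',\infty'$. Put $s_x(a)=x'(a')$ and $m_x=w_\infty$. ∎

For $n\in\mathbb Z$, we may replace $(x',s_x,m_x)$ by $(x'^{p^n},s_x^{p^n},m_x/p^n)$, allowing $x'\in F'^{\rm perf}$.

**Lemma 6.3.** *After such replacements, all the maps $s_x$ equal a single field embedding $s:k\to k'$.*

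*Proof.* Let $y$ be a partner of $x$. For all but finitely many invertible affine maps $\gamma(a)=\lambda a+\mu$ of $k$, some curve $C\subset X$ dominates the line $y=\gamma(x)$. Both $x'$ and $y'$ are nonconstant on $C'$.

For every $a\in k$, the function $(x-a)/(y-\gamma a)$ is constant on $C$. Its divisor is nonzero, since it involves the polar curve of $y$. Write $m_x/m_y=i/j$ in lowest terms. By (6.1), on $C'$ we have
$$(x'-s_x(a))^i=c_a\,(y'-s_y(\gamma a))^j\tag{6.2}$$
for a nonzero constant $c_a$.

These polynomial relations are absolutely irreducible and monic in $x'$. Hence they are the same relation for all $a$. Separating variables, the polynomials $\xi^i-(\xi-1)^i$ and $(\xi-s_y(\gamma0))^j-(\xi-s_y(\gamma1))^j$ are constant. This forces $i$ and $j$ to be powers of $p$.

Any two nice functions have a common partner, so we can arrange that all $m_x$ are equal. Then (6.2) holds with $i=j=1$. Comparing different values of $a$ gives
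$$s_y\circ\gamma=\gamma^*\circ s_x$$
for an invertible affine map $\gamma^*$ of $k'$.

Every invertible affine map $\delta$ of $k$ can be written as $\gamma_1^{-1}\gamma_2$, with neither $\gamma_1$ nor $\gamma_2$ among the finitely many exceptions. So $s_x\circ\delta=\delta^*\circ s_x$ for some affine map $\delta^*$. Evaluating at $0$ and $1$ gives
$$s_x(ab)=s_x(a)s_x(b),\qquad s_x(1-a)=1-s_x(a).$$
Thus $s_x(b-a)=s_x(b)-s_x(a)$ for $b\ne0$. Exchanging $a$ and $b$ gives $s_x(-1)=-1$. Hence $s_x$ is a field embedding.

Finally, $s_y=\gamma^*s_x\gamma^{-1}$ is an affine function of $s_x$, and it fixes $0$ and $1$. So $s_y=s_x$. ∎

In particular, $k$ and $k'$ have the same characteristic.

**Lemma 6.4.** *The map $s$ extends to a field embedding $\sigma:F^{\rm perf}\to F'^{\rm perf}$ with the following property. For each $h$, there is a dense open set on which*
$$\sigma(h)(q')=s(h(q))\quad\text{for all closed points $q$ with }h(q)\in k.\tag{6.3}$$

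*Proof.* Call $h\in F$ *tame* if some element $\sigma(h)\in F'^{\rm perf}$ satisfies (6.3). This element is unique, because the points concerned are dense. Constants and nice functions are tame. Tameness is also preserved by Möbius transformations over $k$, compatibly with $\sigma$.

Let $*$ denote addition, or multiplication of nonzero elements. We show that if $f,g$ are tame and nonconstant, then $f*g$ is tame and $\sigma(f*g)=\sigma f*\sigma g$.

Suppose first that $f,g$ are algebraically independent. Restrict to a dense open set on which (6.3) holds for both, the functions $f,g,\sigma f,\sigma g$ are units, and $(f,g)$ is quasi-finite. If $(f*g)(q)=a\in k$, then $q$ lies on an irreducible curve $C$ on which $f*g=a$. The function $f$ is nonconstant on $C$, so it takes values in $k$ at infinitely many points of $C$. At these points $g$ also takes values in $k$. Hence $\sigma f*\sigma g=s(a)$ on $C'$, and in particular at $q'$.

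Now suppose that $f,g$ are dependent. If $f*g$ is constant, use a Möbius transformation. Otherwise choose a nice $z$ independent of $f$, and let $\bar z$ be its inverse for $*$. Apply the first case successively to the pairs $(f,z)$, $(f*z,g)$ and $(f*z*g,\bar z)$.

Since nice functions generate $F$, every element of $F$ is tame. Extend $\sigma$ by taking $p$-th roots. ∎

**Lemma 6.5.** *Let $\tau$ be an endomorphism of $F^{\rm perf}$ with $\tau(k)\subset k$. Suppose that, for each $h$, we have $\tau(h)(q)=\tau(h(q))$ at all closed points $q$ of a dense open set for which $h(q)\in k$. Then $\tau(h)=h^{p^n}$ for a fixed $n\in\mathbb Z$.*

*Proof.* Let $x$ be nice. The function $\tau(x)$ is constant on infinitely many of the curves $C_a$. By (F2), $\tau(x)=R(x)$ with $R\in k(t)^{\rm perf}$. For almost all $a\in k$ we have $R(a)=\tau(a)$. So $R$ is additive and multiplicative, which gives $R=t^{p^n}$. Then $\tau(a)=a^{p^n}$ on $k$. For every $h$, the functions $\tau(h)$ and $h^{p^n}$ now agree on a dense set. ∎

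**Proposition 6.6.** *The map $\sigma$ is an isomorphism. It carries the valuation ring of each prime divisor $C$ to that of $C'$.*

*Proof.* Construct $\sigma'$ from $\varphi^{-1}$ in the same way. Lemma 6.5, applied on $X'$, shows that $\sigma\sigma'$ is a power of Frobenius. So $\sigma$ and $s$ are isomorphisms.

By (6.3) and Lemma 5.2, for every nonconstant $h$, the divisor $C$ is $h$-vertical if and only if $C'$ is $\sigma(h)$-vertical. Suppose the two valuations did not correspond. Weak approximation would then give an $h$ that is nonconstant on $C$ and such that $\sigma(h)$ vanishes on $C'$. This is a contradiction. ∎

## 7. Proof of Theorem A

We return to the schemes before shrinking. In the next lemma, we also allow both schemes to be of characteristic zero and of finite type over $\mathbb Z$, with $d\ge3$. In that case, a prime divisor is called *vertical* if it has positive characteristic, and *horizontal* otherwise.

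For a prime divisor $C\subset X$, let $\mathcal V(C)$ be the finite set of valuation rings of $F^{\rm perf}$ given by the divisors of the normalization $\tilde X$ that lie over $C$. Call a set of prime divisors *small* if, with finitely many exceptions, its members are $f$-vertical for one fixed nonconstant $f$. In the arithmetic case, require them instead to be vertical.

**Lemma 7.1.** *Let $\sigma:F^{\rm perf}\to F'^{\rm perf}$ be an isomorphism. Suppose that $\sigma\mathcal V(C)=\mathcal V(C')$ for all $C$ outside a small set $\mathcal E$ whose image is also small. Then $\sigma$ defines an isomorphism $X^\natural\cong X'^\natural$ that lifts $\varphi$.*

*Proof.* We first show that the equality holds for every $C$. Suppose that $v\in\mathcal V(C)$ and $\sigma v\notin\mathcal V(C')$. Let $\tilde C\subset\tilde X$ be the divisor of $v$.

By weak approximation, choose $h\in F$ with two properties:

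* $h|_{\tilde C}$ is transcendental over the ground field, or over the prime field in the arithmetic case;
* $\sigma(h)$ vanishes on all divisors of $\tilde X'$ over $C'$.

These conditions are open in the valuation topology, so their solutions do not all lie in a proper subfield. We may thus take $h$ transcendental over $k(f)$, or over $\mathbb Q$ in the arithmetic case. Then $h$ is a root of unity along only finitely many divisors over $\mathcal E$.

The closed points $y\in\tilde C$ at which $h$ is regular with a root-of-unity value are dense in $\tilde C$. Each lies on a component of some divisor $\{h^n=1\}$, and this component differs from $\tilde C$. For a dense set of such $y$, the component does not lie over $\mathcal E$.

Apply the hypothesis to that component. We find that $\sigma(h)$ is a root of unity along a divisor of $\tilde X'$ that passes through a point over $\varphi(\bar y)$, where $\bar y\in C$ is the image of $y$. But $\sigma(h)$ is regular and zero at all points over a dense open subset of $C'$. This is a contradiction. By symmetry, $\sigma\mathcal V(C)=\mathcal V(C')$ for all $C$.

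For a nonempty open $U\subset X$, the ring $\mathcal O(U^\natural)$ is the intersection of the members of $\mathcal V(C)$, over all $C$ that meet $U$. Hence $\sigma\mathcal O(U^\natural)=\mathcal O(U'^\natural)$ for all $U$. Taking $U'$ affine gives compatible morphisms $U^\natural\to U'^\natural$, and taking $U$ affine gives the inverse. The resulting isomorphism carries $U^\natural$ onto $U'^\natural$ for every $U$, so it lifts $\varphi$. ∎

**Existence.** We use induction on $d$. For $d=2$, apply Proposition 6.6 and Lemma 7.1.

Let $d\ge3$. Shrink as in §2 and apply Proposition 5.1. Take regular parameters $u,v$ at a visible codimension-two point $q$, and put $f=u/v$. If $m$ is the minimal polynomial over $k$ of a root of unity, then $v^{\deg m}m(f)$ vanishes at $q$. So some prime divisor through $q$ satisfies $m(f)=0$.

This gives infinitely many visible $f$-vertical divisors. On their images, $\Theta(f)=1$. The divisor of $\Theta(f)$ is nonzero, since it involves the image of $\{u=0\}$. Lemma 5.2 therefore applies to $f$ and a power of $\Theta(f)$.

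Remove closed sets of codimension $\ge2$ so that the two pencils are morphisms to curves $B$ and $B'$. Each generic fibre is the complement of the union of the vertical divisors. So $\varphi$ restricts to a homeomorphism of the generic fibres.

These fibres have dimension $d-1\ge2$ over $k(B)$ and $k'(B')$, which are not locally finite. By induction, we get an isomorphism $\sigma:F^{\rm perf}\to F'^{\rm perf}$ that matches the valuations of the non-vertical divisors of the shrunken varieties. Lemma 7.1 completes the proof.

**Uniqueness.** Two lifts differ by an automorphism $\tau$ of $F^{\rm perf}$ that preserves the perfected local ring of every smooth point of $X$. Take a generic surface $\mathcal X$, and extend scalars to the perfect closure $K$ of its field of constants. By (F1), $K$ is the largest subfield of $\mathcal O(\mathcal X)^{\rm perf}$, so $\tau(K)=K$. If $h(q)=a\in K$, then $\tau(h-a)$ vanishes at $q$. Lemma 6.5 shows that $\tau$ is a power of Frobenius, or the identity in characteristic zero. ∎

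## 8. Proof of Theorem B

We use the following consequence of (F2) and the Ihara–Serre–Tate theorem.

**(8.1)** *On a smooth integral surface over a number field, two $\mathbb Q$-functions that both equal $1$ along infinitely many common curves are multiplicatively dependent.*

Indeed, if neither is $1$, then suitable powers of them are nonconstant and algebraically dependent. They map the surface to a curve in $\mathbb G_m^2$ with infinitely many torsion points.

### Dimension three

If both schemes have positive characteristic, Theorem A applies. So assume that $X'$ has characteristic zero. Shrink until both schemes are affine and smooth, each over $\mathbb Z$ or over a finite field. Put $\mathcal X'=X'_{\mathbb Q}$.

**Step 1: $X$ has characteristic zero.** Otherwise §§4–5 apply as written. Take $f=u/v$ at a visible point, as in §7. There are infinitely many visible divisors on which $f$ is algebraic over the finite prime field and different from $0$ and $1$. On their images, $\Theta(f)=\Theta(1-f)=1$. But the divisors of $\Theta(f)$ and $\Theta(1-f)$ are linearly independent, as the images of $\{u=0\}$ and $\{u=v\}$ show. This contradicts (8.1).

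**Step 2: only finitely many vertical divisors of $X$ are visible.** Suppose that infinitely many are visible. We claim that Proposition 5.1 still holds.

Since $X$ is smooth over $\mathbb Z$, distinct vertical prime divisors are disjoint. Repeat §§4–5 with $X_{\mathbb Q}$ in place of the generic surface of $X$. Use only flags $(Z,q)$ with $Z$ horizontal, allowing $q$ to have any residue characteristic. The proofs need four additions.

*(a) Lemma 2.1(2) holds, with the prime factor horizontal.* Let $N$ be the product of the positive residue characteristics occurring in $P$. First alter the given element modulo $J^n$ so that it is nonzero along each vertical divisor through $P$. Multiply by a unit so that it lies in $\mathcal O(X)$.

Now add $N^na$, where $a\in\mathcal O(X)$ is a general member of the space used in Lemma 2.1 for the points $P\cap X_{\mathbb Q}$. Such elements are Zariski dense in that space. The congruence is preserved, the zero set on $X_{\mathbb Q}$ is irreducible, and no vertical component passes through $P$.

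*(b) Lemma 4.1 holds.* For each vertical divisor $V\not\subset\Delta$ that meets $S$, choose a codimension-two point $r_V\in V\setminus(\Delta\cup S)$. By (a), choose a horizontal prime divisor $Z_V$ through $r_V$ that avoids $S$. Add the $Z_V$ to $Z$, and let $Z_0$ connect all components at points of characteristic zero outside $\Delta$. Require $f_0$ to be nonzero at these connecting points and at the $r_V$.

Apply Remark 3.3(b), with $N$ the product of the positive residue characteristics in $S$. Then $V(u)$ and $V(u-cf)$ miss the fibres over the primes dividing $N$. Invert finitely many other primes to remove their vertical components. Now $T$ and $W$ avoid $S$ and the $r_V$, and $W\cap V(f)\subset T$.

Construct $H$ and $g$ as before. This time $H-\operatorname{div}g$ is supported on $\Delta\cup V(f_0)\cup T$ together with vertical divisors. By (4.1), $H$ avoids $r_V$. Also $g|_{Z_V}=1$. Evaluating at the flag $(Z_V,r_V)$ shows that the coefficient of $V$ is zero. So $\rho(H)$ again lies in the span of the $\rho(D_l)$.

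*(c) Step 1 of Proposition 4.2 produces a horizontal $Z$.* If $q$ lies on a vertical divisor $V$, require the chosen function also to be a unit at another codimension-two point of $V'$.

*(d) Step 1 of Proposition 5.1 needs only horizontal $Z,W_1,W_2$.* Given $f\in U_P$, choose $f_0\in U_P$ that differs from both $1$ and $f$ along each vertical divisor through $P$. This is possible because these divisors are pairwise disjoint. Treat $f_0$ and $f/f_0$ separately. For each of them, $Z$ is horizontal.

By Remark 3.3(a), choose each $W_i$ to meet, and differ from, a fixed visible vertical divisor. Then $W_i$ is horizontal.

This proves the claim. Now take two different primes $\ell_1,\ell_2$ whose fibres have visible components. The divisors of $\Theta(\ell_1)$ and $\Theta(\ell_2)$ are linearly independent. On the other hand, both primes are roots of unity along every vertical divisor of any other characteristic. Infinitely many of those divisors are visible, which contradicts (8.1).

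**Step 3: conclusion.** Apply Step 2 also to $\varphi^{-1}$. After removing finitely many divisors, we have $\varphi(X_{\mathbb Q})=X'_{\mathbb Q}$. Theorem A applies to these surfaces, and Lemma 7.1 gives the required isomorphism for the original schemes.

### Higher dimension

Every closed point of $X$ lies in an integral closed subscheme of dimension three. By the case just proved, $\varphi$ preserves the residue characteristic of every closed point. Both schemes are Jacobson, so $\varphi$ preserves the fibre over each prime. Hence it also preserves the fibre over $\mathbb Q$.

In positive characteristic, apply Theorem A. In characteristic zero, apply Theorem A to the generic fibres and then Lemma 7.1. In every dimension, uniqueness follows from the uniqueness in Theorem A. ∎
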